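# Every $n$-point transportation cost space is $O(\log n)$-isomorphic to $\ell_1^{n-1}$, and the projection constant for Laakso graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the transportation cost space of every $n$-point metric space is within Banach–Mazur distance $O(\log n)$ of $\ell_1^{n-1}$. This order is optimal. We also prove that the projection constant of the space of Lipschitz functions on the $n$-th Laakso graph is $3n/7+O(\sqrt n)$. This closes the gap between the leading constants $3/8$ and $1/2$ of Dilworth, Kutzarova and Ostrovskii.

## 1. Introduction

Let $(M,d)$ be a finite metric space with base point $o$. The transportation cost space $\mathrm{TC}(M)$ is the predual of $\mathrm{Lip}_0(M)$, the space of real functions vanishing at $o$ with the Lipschitz norm. Put
$$\Delta(M)=d_{BM}\big(\mathrm{TC}(M),\ell_1^{|M|-1}\big)=d_{BM}\big(\mathrm{Lip}_0(M),\ell_\infty^{|M|-1}\big).$$
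The projection constant satisfies $\lambda(\mathrm{Lip}_0(M))\le\Delta(M)$.

### Previous results

For the Laakso graphs $\mathcal L_n$, Dilworth, Kutzarova and Ostrovskii [DKO21] proved
$$\frac{3n-5}{8}\le\lambda(\mathrm{Lip}_0(\mathcal L_n))\le\frac{n+3}{2},$$
and hence $\Delta(\mathcal L_n)\ge(3n-5)/8$. They had earlier proved $\Delta(D_n)=\Theta(n)$ for the diamond graphs [DKO20], but left the upper bound for $\Delta(\mathcal L_n)$ open. Medina and Tresch [MT] then proved $\Delta(\mathcal L_n)=O(n)$.

Gartland and Ostrovskii [GO] showed that even the $L_1$-distortion of $\mathrm{TC}(M)$ is $\Omega(\log|M|)$ for planar grids and for a large class of recursive graph families, including the Laakso graphs. Grids of higher dimension are treated in [GORY].

For a general $n$-point space, the results of Charikar [Ch] and Fakcharoenphol–Rao–Talwar [FRT] embed $\mathrm{TC}(M)$ into $L_1$ with distortion $O(\log n)$. The target can be taken to be $\ell_1^{O(n\log n)}$ [BMSZ, Theorem 15], and there is a complemented version [Sch, Corollary 4.10]. These embeddings are not onto. Whether the projection constant alone controls the distance to $\ell_\infty^N$ is the open finite-dimensional $P_\lambda$ problem. I know of no earlier bound on $\Delta(M)$, valid for all $n$-point spaces, that is better than a power of $n$.

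### New results

Write $|x|=d(x,o)$. All balls are closed. Call $M$ **$n$-local** if $|B(x,|x|/4)|\le n$ for every $x$. Every $n$-point space is $n$-local.

**Theorem 1.** There is an absolute constant $C$ such that $\Delta(M)\le C\log n$ for every $n\ge2$ and every finite $n$-local space $M$. In particular, every $n$-point metric space satisfies
$$d_{BM}\big(\mathrm{TC}(M),\ell_1^{n-1}\big)\le C\log n .$$

Thus the upper bounds of [DKO20] and [MT] hold, up to a constant, for all finite metric spaces, and Laakso graphs have the largest possible order of $\Delta$. It also follows that $\Delta(M)=\Theta(\log|M|)$ for all the families in [GO, GORY] mentioned above.

**Theorem 2.** There is an absolute constant $C$ such that, for all $n\ge1$,
$$\frac{3n}{7}+\frac{39}{49}\le\lambda(\mathrm{Lip}_0(\mathcal L_n))\le\frac{3n}{7}+C\sqrt n .$$
In particular, $\Delta(\mathcal L_n)\ge 3n/7+39/49$.

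We do not determine the leading constant of $\Delta(\mathcal L_n)$.

### Method

A natural way to build a basis is to predict a function at each scale from the next coarser scale and record the errors. The stochastic bases of [MT] have this triangular form. In a general metric space, the losses at successive scales may multiply.

We prevent this by carrying local polynomials, rather than values, from scale to scale. Their coefficients require extra coordinates. We keep the number of these small enough to be absorbed by an $\ell_\infty$ summand of $\mathrm{Lip}_0(M)$. The finest scales are handled by induction on the locality parameter.

Section 3 adapts the ball-growth argument of [FRT] and the locally varying exponential weights and local-lemma technique of [ABN]. The extension operator in Section 4 is of Whitney type, in the spirit of [LN].

Throughout, $a\lesssim b$ means $a\le Cb$ with $C$ absolute. Direct sums carry the maximum norm. Distances between probability vectors are $\ell_1$-distances.

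## 2. Three reductions

Let $D(n)$ be the supremum of $\Delta(M)$ over finite $n$-local spaces. Part (b) below is a variant of a result in [DKO20], and (c) is the standard density-net construction.

**Lemma 3.** Let $|M|=N+1\ge2$.

(a) $D(n)\lesssim n^2$.

(b) There is $M'\subset M$ containing $o$ such that $\mathrm{Lip}_0(M)$ is $5$-isomorphic to $\mathrm{Lip}_0(M')\oplus\ell_\infty^m$, with $m\ge|M'|-1$.

(c) For each integer $s\ge1$ there is $A\subset M$ containing $o$, with $|A|-1\le N/s$ and $|B(x,d(x,A)/4)|\le s$ for all $x$.

*Proof.* (a) Let $M$ be $n$-local. Join $x,y\ne o$ if $d(x,y)\le\min(|x|,|y|)/(8n)$. A path of at most $n$ steps from $x$ stays in $B(x,|x|/4)$. So the component of $x$ has at most $n$ points and lies in that ball.

Take a minimum spanning tree of each component and join one of its points to $o$. The resulting tree metric satisfies $d_T\ge d$, and $d_T\le nd$ within each component. Also $d_T(x,o)\le2n|x|$. For $x,y$ in different components, $|x|+|y|\le(16n+1)d(x,y)$. Hence $d_T\lesssim n^2d$. The Lipschitz space of a weighted tree is isometric to $\ell_\infty^N$.

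(b) Join each $x$ to a nearest neighbour $\bar x$, breaking ties by a fixed order on unordered pairs. This gives a forest. Two-colour it, and let $W$ be the larger of the two colour classes after $o$ is removed. Put $M'=M\setminus W$. Then $|W|\ge|M'|-1$, and $\bar x\in M'$ for $x\in W$. The bijection
$$f\mapsto\Big(f|_{M'},\ \Big(\frac{f(x)-f(\bar x)}{d(x,\bar x)}\Big)_{x\in W}\Big)$$
has norm at most $1$. Its inverse has norm at most $5$, because $d(x,\bar x),d(y,\bar y)\le d(x,y)$ for $x\ne y$.

(c) If $N<s$, take $A=\{o\}$. Otherwise let $R(x)$ be the least radius with $|B(x,R(x))|>s$. Choose disjoint balls $B(x,R(x))$ greedily, in order of increasing radius. Let $A$ consist of $o$ and their centres. There are at most $(N+1)/(s+1)\le N/s$ centres, and $d(x,A)\le2R(x)$ for all $x$. ∎

For $A$ as in (c), let $M/A$ be obtained by collapsing $A$ to the base point, with metric $\min\{d(x,y),d(x,A)+d(y,A)\}$. This space is $s$-local. Its Lipschitz space is isometric to $\mathrm{Lip}_A(M)$, the space of Lipschitz functions on $M$ vanishing on $A$.

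## 3. Sparse partitions of unity

**Lemma 4.** There are absolute constants $n_0,C_0\ge1$ with the following property. Let $n\ge n_0$ and $K=C_0\log n$, and let $M$ be $n$-local. For each $j\in\mathbb Z$, let $Z_j\ni o$ be a set whose distinct points are more than $2^j$ apart.

Then there are disjoint finite sets $I_j$ and probability vectors $\pi_j(x)=(\varphi_b(x))_{b\in I_j}$, for $x\in M$, such that:

- **(P1)** For $b\in I_j$, the support of $\varphi_b$ is nonempty and has diameter at most $2^j$.
- **(P2)** $\sum_j2^j\|\pi_j(x)-\pi_j(y)\|\le Kd(x,y)$.
- **(P3)** A ball of radius $\delta\le2^j/1600$ meets at most $K^2\exp(K\delta2^{-j})$ of the supports indexed by $I_j$.
- **(P4)** $\pi_j(x)=\pi_j(y)$ if $d(x,y)\le2^j/n^2$.
- **(P5)** Each $z\in Z_j$ has an index $(j,z)\in I_j$ with $\varphi_{(j,z)}=1$ on $B(z,2^j/8)$.

*Proof.* Fix $j$, and put $r=2^j$ and $R=r/200$. Define
$$G(x)=2+2\log\frac{|B(x,3R)|}{|B(x,R/4)|}.$$
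Call $x$ *remote* if $|x|\ge r/16$. For remote $x$ we have $|B(x,3R)|\le n$, so $G(x)\le3\log n$.

**Step 1: a slowly varying kernel.** Set
$$\gamma(y)=2+2\log\frac{|B(y,2R)|}{|B(y,R/2)|},\qquad \tilde\gamma(x)=\max_y\gamma(y)\Big(1-\frac{8d(x,y)}R\Big)_+ .$$
For $c\in M$ set
$$h_c(x)=\exp\big(\tilde\gamma(x)(1-d(x,c)/R)_+\big)-1,\qquad H=\sum_ch_c,\qquad q_c=h_c/H .$$
Since $\tilde\gamma\ge\gamma$,
$$H(x)\ge|B(x,R/2)|\,(e^{\gamma(x)/2}-1)\ge|B(x,2R)|.$$

We have $\gamma\le G(x)$ on $B(x,R/4)$. So on $B(x,R/8)$ the function $\tilde\gamma$ is at most $G(x)$ and is $8G(x)/R$-Lipschitz. Let $\delta\le R/8$, $y\in B(x,\delta)$ and $\tau=9G(x)\delta/R$. Then
$$|h_c(y)-h_c(x)|\le(e^\tau-1)\big(1+\min(h_c(x),h_c(y))\big),$$
and the left side vanishes unless $c\in B(x,2R)\cap B(y,2R)$. With $\theta=2(e^\tau-1)$, it follows that
$$\sum_c\max_{y\in B(x,\delta)}|h_c(y)-h_c(x)|\le\theta H(x),\qquad |H(x)-H(y)|\le\theta H(y).$$
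Therefore $\sum_c\max_y|q_c(y)-q_c(x)|\le\theta(1+\theta)+\theta\le e^{4\tau}-1$. Hence
$$\sum_c\operatorname{osc}_{B(x,\delta)}q_c\le e^{72G(x)\delta/R}-1.\tag{1}$$

**Step 2: sampling.** Let $\mu=(\log n)^2$. For each $c$, take an independent Poisson process of intensity $\mu$ on $(0,1)$. Each of its points $v$ gives a set $\{q_c>v\}\subset B(c,R)$. We count these sets with multiplicity. A set *cuts* a ball if it meets the ball but does not contain it.

We claim that, with positive probability, every remote $x$ satisfies:

1. $x$ lies in at least $\mu/2$ and at most $3\mu$ sets.
2. For each $\delta\le R/8$, at most $2\mu(e^{72G(x)\delta/R}-1)+4\log n$ sets cut $B(x,\delta)$.

The first count is Poisson with mean $\mu$. The second is Poisson with mean $\mu$ times the left side of (1). A Poisson variable $X$ satisfies
$$\Pr(X>2\mathbb EX+a)\le e^{-a},\qquad \Pr(X<\mathbb EX/2)\le e^{-\mathbb EX/8}.$$
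There are at most $n$ distinct balls in condition 2. So for large $n$, failure at $x$ has probability at most $2n^{-3}$.

Failure at $x$ depends only on the processes with $c\in B(x,9R/8)$. It is therefore independent of the family of all failures at points outside $B(x,3R)$, a ball with at most $n$ points. Since $e\cdot2n^{-3}\cdot n\le1$, the Lovász local lemma proves the claim. Fix such an outcome.

Put $\eta=R/(10^4\log n)$. For large $n$ and remote $x$, at most $\mu/4$ sets cut $B(x,\eta)$. So at least $\mu/4$ sets contain this ball.

**Step 3: the functions.** Discard the sets that meet $\bigcup_{z\in Z_j}B(z,r/8)$. Each remaining set $S$ consists of remote points and has diameter at most $2R$, so $|S|\le n$.

Let $0=v_0<\dots<v_m$, where $m\le n$, be the values of
$$f_S^0(x)=\min\{1,\ d(x,M\setminus S)/\eta\}.$$
Let $f_S(x)$ be the sum of those gaps $v_i-v_{i-1}$ that exceed $1/(2n)$ and have $v_i\le f_S^0(x)$. Then
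$$f_S\ge f_S^0-\tfrac12,\qquad |f_S(x)-f_S(y)|\le|f^0_S(x)-f^0_S(y)|.$$
Moreover, $f_S(x)=f_S(y)$ if $d(x,y)\le\eta/(2n)$. Omit the identically zero functions and put
$$\varphi_S=\frac{f_S}{\max\{\sum_{S'}f_{S'},\ \mu/8\}}.$$

If $d(x,Z_j)>r/4$, then $\sum_Sf_S(x)\ge\mu/8$. So $1-\sum_S\varphi_S$ is supported in the balls $B(z,r/4)$, $z\in Z_j$, which are more than $r/2$ apart. Let $\varphi_{(j,z)}$ be its restriction to $B(z,r/4)$. The functions $\varphi_S$ and $\varphi_{(j,z)}$ make up $\pi_j$.

**Step 4: verification.** Properties (P1), (P4) and (P5) follow from the construction for large $n$. For a ball with remote centre, (P3) follows from conditions 1 and 2 if $C_0$ is large. Any other ball in (P3) lies in $B(o,r/8)$ and meets just one support.

For (P2), write $d=d(x,y)>0$ and suppose first that $d\le R/16$. If $x$ is not remote, then $\pi_j(x)=\pi_j(y)$. If $x$ is remote, we claim that
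$$\|\pi_j(x)-\pi_j(y)\|\lesssim G(x)d/R.\tag{2}$$

We may assume $G(x)d\le R$. A set with $f_S(x)\ne f_S(y)$ cuts $B(x,d+\eta)$. Since $\log n\lesssim\mu\eta/R$, condition 2 shows that there are $\lesssim\mu G(x)(d+\eta)/R$ such sets. For each of them, $|f_S(x)-f_S(y)|\le\min(1,d/\eta)$. Thus
$$\sum_S|f_S(x)-f_S(y)|\lesssim\mu G(x)d/R.$$
The map $v\mapsto v/\max(\|v\|_1,\mu/8)$ is $16/\mu$-Lipschitz on $\ell_1$. Including the functions $\varphi_{(j,z)}$ at most doubles the difference. This proves (2).

Now sum over $j$. The scales with $2^j<3200d$ contribute $O(d)$ to (P2), and those with $2^j\ge n^2d$ contribute nothing. There are $O(\log n)$ other scales. Over those at which $x$ is remote, the logarithms in the definition of $G(x)$ telescope to at most $4\log n$. So (2) gives (P2). ∎

## 4. An isomorphism with few extra coordinates

**Proposition 5.** Let $n$ be sufficiently large, $K=C_0\log n$ and $s=\lceil\exp(K^{1/4})\rceil$. If $M$ is $n$-local and $|M|=N+1$, then for some $m\le N$,
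$$d_{BM}\big(\mathrm{Lip}_0(M)\oplus\ell_\infty^m,\ \ell_\infty^{N+m}\big)\lesssim K+D(s)\log s .$$

The proof occupies this section.

### 4.1. Parameters and charts

Let $\varepsilon\in(0,1)$ be a small absolute constant, to be fixed in §4.6. Until then, implied constants do not depend on $\varepsilon$, although the lower threshold for $n$ may.

Let $t$ and $u$ be the least integers such that
$$K2^{-t}\le\varepsilon,\qquad K2^{-u}\le\tfrac18\log s,$$
and put $L=\lceil2\log_2n\rceil+1$. For large $n$ we have $12\le u\le t<L\lesssim K$ and $t\lesssim\log K$. Rescale $M$ so that all nonzero distances exceed $2^L$.

Take $A$ from Lemma 3(c). Working downwards from large $j$, choose nested nets $o\in A_{j+1}\subset A_j\subset A$. Distinct points of $A_j$ are more than $2^j$ apart, and every point of $A$ is within $2^j$ of $A_j$. Thus $A_j=A$ for $j\le L$, and $A_j=\{o\}$ for large $j$. Apply Lemma 4 with $Z_j=A_j$.

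Put $\rho(x)=\max\{1,d(x,A)\}$. We construct probability measures $\nu_x$ on $\mathbb Z_{\ge0}\times A$, whose atoms $(i,a)$ we call the *charts* of $x$. They will satisfy
$$d(x,a)\le2^i,\qquad \rho(x)\le2^i\le8\rho(x)\qquad\text{for each chart }(i,a)\text{ of }x,\tag{3}$$
$$\max\{\rho(x),\rho(y)\}\,\|\nu_x-\nu_y\|\lesssim(\log s)\,d(x,y).\tag{4}$$

For $a\in A$, let $\nu_a$ be the point mass at $(0,a)$. For the other points, apply Lemma 4 to the $s$-local space $M/A$, with every $Z_j$ consisting of the base point. Call the resulting vectors $\pi'_j$. For each of their indices $b$, fix a point $y_b$ in the corresponding support and a nearest point $a_b\in A$ to $y_b$.

Given $x\notin A$, choose $i$ with probability
$$\chi_i(x)=\big(1-|i-2-\log_2\rho(x)|\big)_+,$$
and then choose $b$ according to $\pi'_{i-3}(x)$. Let $\nu_x$ be the law of $(i,a_b)$.

Here $2^{i-3}<\rho(x)<2^{i-1}$. By (P1), the quotient distance from $x$ to $y_b$ is at most $2^{i-3}<d(x,A)$, so it equals $d(x,y_b)$. Hence $d(x,a_b)\le2\cdot2^{i-3}+\rho(x)\le2^i$, which proves (3).

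Inequality (4) is trivial if $x=y$ or $d(x,y)\ge\frac12\max\{\rho(x),\rho(y)\}$. Otherwise $x,y\notin A$, the numbers $\rho(x)$ and $\rho(y)$ are within a factor $2$, and $\sum_i|\chi_i(x)-\chi_i(y)|\lesssim d(x,y)/\rho(x)$. Then (4) follows from (P2) for $\pi'$.

For a chart $(i,a)$ of $x$, define a sequence of probability vectors by
$$\xi^{x,i,a}_j=\begin{cases}\pi_j(a),&j<i+u,\\ \pi_j(x),&j\ge i+u.\end{cases}$$

### 4.2. Nodes and polynomials

A *window of level* $k\ge0$ is a tuple $\sigma=(b_k,\dots,b_{k+t})\in I_k\times\dots\times I_{k+t}$. For a sequence $\xi$ of probability vectors, write $\xi(\sigma)=\prod_{j=k}^{k+t}\xi_j(b_j)$. Put
$$M_\sigma=\{x:\ \xi^{x,i,a}(\sigma)>0\text{ for some chart }(i,a)\text{ of }x\text{ with }i\le k\}.$$
Call $\sigma$ a *node* if $M_\sigma\ne\emptyset$. Unless stated otherwise, $k$ denotes the level of the node $\sigma$.

Fix a point in the support of each $\varphi_b$, choosing $z$ when $b=(j,z)$. Let $x_\sigma$ be the point fixed for $b_k$. By (P1) and (3),
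$$M_\sigma\subset U_\sigma:=B(x_\sigma,2^{k+1}).$$

Let $\Lambda_\sigma$ be the set of $b\in I_{k+t+1}$ for which $\varphi_b$ is not identically zero on $M_\sigma$. For such $b$, write $\sigma b=(b_{k+1},\dots,b_{k+t},b)$. Since $u\le t$,
$$x\in M_\sigma,\quad \varphi_b(x)>0\quad\Longrightarrow\quad x\in M_{\sigma b}.\tag{5}$$
Thus $\sigma b$ is a node of level $k+1$, and $M_\sigma\cap M_{\sigma b}\ne\emptyset$.

Introduce a formal variable $X_b$ for each index $b$. We evaluate polynomials and their formal derivatives at $x\in M$ by substituting
$$X_b=\Phi_b(x):=2^j\varphi_b(x)/K\qquad(b\in I_j).$$
By (P2), $\sum_b|\Phi_b(x)-\Phi_b(y)|\le d(x,y)$.

All our polynomials are *multilinear*, meaning of degree at most one in each variable. For a finite set $J$ of indices, let $\partial_J$ be the corresponding mixed derivative. Put
$$[p]_{k,x}=\max_{J\ne\emptyset}2^{k(|J|-1)}|\partial_Jp(x)|.$$
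Taylor's formula and the inequality
$$\prod_b\big(1+2^{-k}|\Phi_b(x)-\Phi_b(y)|\big)\le\exp\big(2^{-k}d(x,y)\big)$$
show that, whenever $d(x,y)\lesssim2^k$,
$$[p]_{k,y}\lesssim[p]_{k,x},\qquad |p(x)-p(y)|\lesssim[p]_{k,x}\,d(x,y).\tag{6}$$
The constants do not depend on the degree or on the number of variables.

Let $V_\sigma$ be the set of $b\in\bigcup_{j>k+t}I_j$ for which $\varphi_b$ is nonconstant on $U_\sigma$. By (P4) and (P3),
$$V_\sigma\subset\bigcup_{k+t<j<k+L}I_j,\qquad |V_\sigma|\lesssim K^3.\tag{7}$$
Let $\mathcal P_\sigma$ be the space of multilinear polynomials of degree at most $2t$ in the variables indexed by $V_\sigma$, with norm
$$\|p\|_\sigma=\max\{2^{-k}|p(x_\sigma)|,\ [p]_{k,x_\sigma}\}.$$
We use the same formula for polynomials of higher degree. The Taylor coefficients at $x_\sigma$ identify $\mathcal P_\sigma$ with a weighted $\ell_\infty$ space.

Let $\mathcal P$ be the space of finitely supported families $p=(p_\sigma)$ with $p_\sigma\in\mathcal P_\sigma$, normed by $\max_\sigma\|p_\sigma\|_\sigma$.

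### 4.3. The prediction operator

Put $\kappa=K2^{-t-1}\le\varepsilon/2$. For each node $\sigma$, fix $b^*\in\Lambda_\sigma$. Given $p\in\mathcal P$, let $c_\sigma=p_{\sigma b^*}(x_\sigma)$ and form the polynomial
$$c_\sigma+\kappa2^{-k}\sum_{b\in\Lambda_\sigma}X_b\,(p_{\sigma b}-c_\sigma).$$
It is multilinear of degree at most $2t+1$, since no $p_{\sigma b}$ involves a variable indexed by $I_{k+t+1}$.

Substitute $\Phi_b(x_\sigma)$ for each variable $X_b$ with $b\notin V_\sigma$, and call the result $q_\sigma$. The substituted variables that occur are constant on $U_\sigma$. Also $\kappa2^{-k}\Phi_b=\varphi_b$ for $b\in\Lambda_\sigma$. Hence, for $x\in M_\sigma$ and $J\subset V_\sigma$,
$$\partial_Jq_\sigma(x)=\sum_{b\in\Lambda_\sigma}\varphi_b(x)\,\partial_Jp_{\sigma b}(x)\qquad\text{if }J\cap\Lambda_\sigma=\emptyset,\tag{8}$$
$$\partial_Jq_\sigma(x)=\kappa2^{-k}\,\partial_{J\setminus\{b\}}(p_{\sigma b}-c_\sigma)(x)\qquad\text{if }b\in J\cap\Lambda_\sigma.\tag{9}$$
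Formula (8) includes the case $J=\emptyset$.

Let $(Tp)_\sigma$ be the Taylor polynomial of $q_\sigma$ of degree $2t$ at $x_\sigma$. It depends linearly on $p$, and only on the components of level $k+1$. So $\mathrm{Id}-T$ is a bijection of $\mathcal P$.

For $z\in A_{k+t}$, the window $\sigma(k,z)=((k,z),\dots,(k+t,z))$ is a node, and $x_{\sigma(k,z)}=z$. Call it *idle* if $z\in A_{k+L}$. In that case (P5) and (7) show that neither $\sigma(k,z)$ nor $\sigma(k+1,z)$ has any variables, and that
$$(Tp)_{\sigma(k,z)}=p_{\sigma(k+1,z)}.$$
Define
$$\mathcal A=\{\alpha\in\mathcal P:\ \alpha_\sigma=0\text{ for all idle }\sigma\},$$
$$\mathcal P^0=(\mathrm{Id}-T)^{-1}\mathcal A=\{p\in\mathcal P:\ p_{\sigma(k,z)}=p_{\sigma(k+1,z)}\text{ whenever }z\in A_{k+L}\}.$$
Finite support forces $p_{\sigma(k,o)}=0$ for all $k$ when $p\in\mathcal P^0$.

### 4.4. The dimension count

We show that $\dim\mathcal A\le N$.

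Let $\sigma=(b_k,\dots,b_{k+t})$ be a node, witnessed by $x$ and a chart $(i,a)$ with $i\le k$. Choose $z\in A_{k-t}$ with $d(a,z)\le2^{k-t}$, and put $i'=\max(i,k-u)$. For $k\le j\le k+t$ there are two cases.

- If $j<i'+u$, then $i'=i$, and the support of $\varphi_{b_j}$ contains $a\in B(z,2^{k-t})$.
- If $j\ge i'+u$, that support contains $x\in B(z,2^{i'+1})$.

In both cases the radius is at most $2^{j+1-u}\le2^j/1600$. If $z\in A_{k+L}$, then (P5) gives $\sigma=\sigma(k,z)$, which is idle. In any case, (P3) bounds the number of nodes with given $(k,z,i')$ by
$$(eK^2)^{t+1}\exp\Big(\sum_{j\ge i'+u}K2^{i'+1-j}\Big)=(eK^2)^{t+1}\exp(4K2^{-u})\le(eK^2)^{t+1}\sqrt s .$$

There are at most $u+1$ choices of $i'$. Each $z\in A\setminus\{o\}$ belongs to $A_{k-t}\setminus A_{k+L}$ for at most $t+L$ values of $k$, and $o$ never does. By (7), $\dim\mathcal P_\sigma\le(|V_\sigma|+1)^{2t}=\exp(O(\log^2K))$. Since $\log s\ge K^{1/4}$, for large $n$ we obtain
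$$\dim\mathcal A\le\frac Ns\,\sqrt s\,\exp(O(\log^2K))\le N.$$

### 4.5. The isomorphism and its norm

Call a pair $(x,\xi)$ *$k$-admissible* if $\xi_j=\pi_j(x)$ for $j>k+t$, and $x\in M_\sigma$ for every window $\sigma$ of level $k$ with $\xi(\sigma)>0$. By (5), it is then also $(k+1)$-admissible. For such a pair and $p\in\mathcal P$, write
$$P_k(x,\xi)=\sum_{\sigma\text{ of level }k}\xi(\sigma)\,p_\sigma(x).$$
Each pair $(x,\xi^{x,i,a})$ is $i$-admissible, so we can define
$$Ep(x)=\sum_{(i,a)}\nu_x(i,a)\,P_i(x,\xi^{x,i,a}).$$
For $a\in A$ this gives $Ep(a)=p_{\sigma(0,a)}$.

Let
$$\mathcal W=\{w\in\mathcal P^0:\ w_{\sigma(0,a)}=0\text{ for all }a\in A\}.$$
This space is obtained from a weighted supremum norm by equating some coordinates and setting some to zero. So it is isometric to $\ell_\infty^m$, where $m\le\dim\mathcal P^0=\dim\mathcal A\le N$.

For $(f,w)\in\mathrm{Lip}_0(M)\oplus\mathcal W$, put $p_\sigma=f(x_\sigma)+w_\sigma$. Then $p\in\mathcal P^0$. Define
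$$\Psi(f,w)=(g,\alpha):=(f-Ep,\ p-Tp)\in\mathrm{Lip}_A(M)\oplus\mathcal A.$$
This is a linear bijection. Indeed, $\alpha$ determines $p\in\mathcal P^0$. Then $f=g+Ep$ and $w_\sigma=p_\sigma-f(x_\sigma)$ give the unique preimage of $(g,\alpha)$.

We shall prove
$$\|\alpha\|\lesssim\|(f,w)\|,\qquad \mathrm{Lip}(g)\lesssim(\log s)\|(f,w)\|,\tag{10}$$
$$\|(f,w)\|\lesssim K\|\alpha\|+\mathrm{Lip}(g).\tag{11}$$

*Proof of (10).* Let $\|(f,w)\|\le1$. By (6),
$$|p_\sigma(y)-f(y)|\lesssim2^k,\qquad[p_\sigma]_{k,y}\lesssim1\qquad\text{whenever }d(y,x_\sigma)\lesssim2^k.\tag{12}$$
Fix $x\in M_\sigma$, and apply (12) to $\sigma$ and to the nodes $\sigma b$. In particular, $|p_{\sigma b}(x)-c_\sigma|\lesssim2^k$. Formulas (8) and (9) now give
$$|q_\sigma(x)-p_\sigma(x)|\lesssim2^k,\qquad [q_\sigma]_{k,x}\lesssim1.$$
By (6), $\|p_\sigma-q_\sigma\|_\sigma\lesssim1$. Taylor truncation does not increase this norm, so $\|\alpha\|\lesssim1$.

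Next write $Ep(x)=\sum_\sigma\mu_x(\sigma)p_\sigma(x)$, where
$$\mu_x(\sigma)=\sum_a\nu_x(k,a)\,\xi^{x,k,a}(\sigma)$$
is a probability measure on nodes. Let $d=d(x,y)$ and $\rho=\max\{\rho(x),\rho(y)\}$. For a chart $(i,a)$ common to $x$ and $y$, (P2) and (3) give
$$\sum_j\|\xi_j^{x,i,a}-\xi_j^{y,i,a}\|\le K2^{-i-u}d\le(\log s)\,d/\rho.$$
Together with (4), this yields $\|\mu_x-\mu_y\|\lesssim(\log s)\,d/\rho$.

Couple $\mu_x$ and $\mu_y$ so that the nodes differ with probability $\frac12\|\mu_x-\mu_y\|$. By (6), (12) and (3), the two values differ by $O(d)$ when the nodes agree, and by $O(\rho+d)$ otherwise. Thus $\mathrm{Lip}(Ep)\lesssim\log s$, which proves (10). ∎

### 4.6. The norm of the inverse

We prove (11). Let $\|\alpha\|\le1$ and $p=(\mathrm{Id}-T)^{-1}\alpha$. Put
$$\Gamma=\max_\sigma\max_{x\in M_\sigma}[p_\sigma]_{k,x}<\infty,\qquad \Theta=1+\Gamma/K^2,\qquad\beta_\sigma=p_\sigma-q_\sigma.$$
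The polynomials $\beta_\sigma$ and $\alpha_\sigma$ differ only in their Taylor terms of degree $2t+1$. By (8) and (9), the weighted coefficients of these terms are at most $\kappa2^{1-2t}\Gamma\le\Gamma/K^2$. Hence
$$\|\beta_\sigma\|_\sigma\le\Theta.\tag{13}$$

**A comparison estimate.** Let $(x,\xi)$ be $k$-admissible and $(y,\zeta)$ be $k'$-admissible. Let $l\ge\max(k,k')$, and suppose that $\xi_j=\pi_j(x)$ and $\zeta_j=\pi_j(y)$ for all $j\ge l$. We claim that
$$|P_k(x,\xi)-P_{k'}(y,\zeta)|\lesssim\Theta\,\big(Kd(x,y)+2^l\big).\tag{14}$$
We also claim that the term $2^l$ can be omitted if $k=k'$ and $\xi_j=\zeta_j$ for $j<l$.

By (8) with $J=\emptyset$, for $i\ge k$,
$$P_i(x,\xi)-P_{i+1}(x,\xi)=\sum_{\sigma\text{ of level }i}\xi(\sigma)\,\beta_\sigma(x).\tag{15}$$
By (13) and (6), the right side is $O(2^i\Theta)$. So, at a cost of $O(2^l\Theta)$, we may assume $k=k'$. Since $P_i=0$ for large $i$, it remains to compare the right sides of (15) for the two pairs and sum over $i\ge k$.

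At level $i$, the two product measures on windows are at distance at most $\sum_{j=i}^{i+t}\|\xi_j-\zeta_j\|$. Their unshared parts therefore contribute, in total,
$$\lesssim\Theta\sum_{i\ge k}2^i\sum_{j=i}^{i+t}\|\xi_j-\zeta_j\|\lesssim\Theta\sum_{j\ge k}2^j\|\xi_j-\zeta_j\|.$$
By (P2), this satisfies both claimed bounds.

On the shared part we have $x,y\in M_\sigma$. So $d:=d(x,y)\le2^{i+2}$, and $|\beta_\sigma(x)-\beta_\sigma(y)|\lesssim\Theta d$. By (P4), this difference vanishes if $2^i\ge n^2d$. Only $O(\log n)$ levels contribute, for a total of $O(\Theta Kd)$. This proves both claims.

An individual value $p_\sigma(x)$, with $x\in M_\sigma$, has the form $P_k(x,\xi)$. Take $\xi_j$ to be the point mass at $b_j$ for $k\le j\le k+t$, and $\pi_j(x)$ for larger $j$. So (14) applies to this value with any $l\ge k+t+1$.

**The bound for $\Gamma$.** Fix $\sigma$, $x\in M_\sigma$ and a nonempty $J\subset V_\sigma$. Put
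$$Y=2^{k(|J|-1)}|\partial_Jp_\sigma(x)|.$$
In the decomposition $p_\sigma=q_\sigma+\beta_\sigma$, the second term contributes $O(\Theta)$ to $Y$. There are four cases.

*Case 1: $|J|\ge2$ and $J\cap\Lambda_\sigma=\emptyset$.* The weight of $\partial_J$ at level $k$ is at most half its weight at level $k+1$. By (8) and (5), $Y\le\Gamma/2+O(\Theta)$.

*Case 2: $|J|\ge2$ and $J\cap\Lambda_\sigma\ne\emptyset$.* By (9) and (6), $Y\lesssim\varepsilon\Gamma+\Theta$.

*Case 3: $J=\{b\}$ with $b\in\Lambda_\sigma$.* Choose $y\in M_\sigma\cap M_{\sigma b}$ and $y^*\in M_\sigma\cap M_{\sigma b^*}$. By (6), (14) and $K\le2^t$,
$$|p_{\sigma b}(x)-c_\sigma|\lesssim2^k\Gamma+|p_{\sigma b}(y)-p_{\sigma b^*}(y^*)|\lesssim2^k\Gamma+2^{k+t}\Theta.$$
By (9), $Y\lesssim\varepsilon\Gamma+K\Theta$.

*Case 4: $J=\{b\}$ with $b\notin\Lambda_\sigma$.* By (8) and (5), there is a node $\tau$ of level $k+1$ with $x\in M_\tau$ and
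$$|\partial_Jp_\sigma(x)|\le|\partial_Jp_\tau(x)|+O(\Theta).$$
Repeat this step. By (7), within $L$ steps we reach a node at which either $X_b$ is not a variable or Case 3 applies. Since $L\lesssim K$, again $Y\lesssim\varepsilon\Gamma+K\Theta$.

The four cases give, with an absolute constant $C_1\ge1$,
$$\Gamma\le\Gamma/2+C_1\big(\varepsilon\Gamma+K+\Gamma/K\big).$$
Now fix $\varepsilon=1/(8C_1)$, and take $n$ so large that $K\ge8C_1$. Then
$$\Gamma\lesssim K,\qquad\Theta\lesssim1,\qquad2^t\lesssim K.$$

**The bound for $f$.** Couple $\nu_x$ and $\nu_y$ so that the charts differ with probability $\frac12\|\nu_x-\nu_y\|$. If the charts agree, use (14) without the term $2^l$. For different charts $(i,a)$ and $(i',a')$, use (14) with $l=\max(i,i')+u$. By (3) and (4),
$$|Ep(x)-Ep(y)|\lesssim(K+2^u\log s)\,d(x,y)\lesssim Kd(x,y).$$
Hence $\mathrm{Lip}(f)\lesssim K+\mathrm{Lip}(g)$.

**The bound for $w$.** We have $[w_\sigma]_{k,x_\sigma}=[p_\sigma]_{k,x_\sigma}\lesssim K$. Choose $x\in M_\sigma$. By (3), there is $a\in A$ with $d(x,a)\le2^k$. Since $f(a)=P_0(a,\xi^{a,0,a})$, estimate (14) gives
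$$|p_\sigma(x)-f(a)|\lesssim K2^k+2^{k+t}\lesssim K2^k.$$
By (6),
$$2^{-k}|w_\sigma(x_\sigma)|=2^{-k}|p_\sigma(x_\sigma)-f(x_\sigma)|\lesssim K+\mathrm{Lip}(f).$$
By homogeneity, this proves (11).

**End of the proof of Proposition 5.** Since $M/A$ is $s$-local, there is an isomorphism $S$ from $\mathrm{Lip}_A(M)$ onto an $\ell_\infty$ space with
$$\|S\|\le1/\log s,\qquad \|S^{-1}\|\le D(s)\log s.$$
The space $\mathcal A$ is isometric to an $\ell_\infty$ space. By (10) and (11), the bijection $(f,w)\mapsto(Sg,\alpha)$ has norm $O(1)$, and its inverse has norm $O(K+D(s)\log s)$. ∎

## 5. Proof of Theorem 1

Let $M$ be $n$-local, and take $M'$ from Lemma 3(b). Then $M'$ is also $n$-local. The $\ell_\infty$ summand in that lemma has dimension at least $|M'|-1$. It therefore supplies all the extra coordinates needed to apply Proposition 5 to $M'$. Hence there are absolute constants $C_2,n_1$ such that
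$$D(n)\le C_2\big(\log n+D(s)\log s\big)\qquad(n\ge n_1).$$

Since $\log s\lesssim(\log n)^{1/4}$, we may increase $n_1$ so that $s<n$ and $C_2(\log s)^2\le\frac12\log n$ for $n\ge n_1$. By Lemma 3(a), there is $C\ge2C_2$ such that $D(n)\le C\log n$ for $2\le n<n_1$. For $n\ge n_1$, induction gives
$$D(n)\le C_2\log n+CC_2(\log s)^2\le C\log n.\qquad∎$$

## 6. Proof of Theorem 2

The notation in this section is independent of Sections 2–5.

The graph $\mathcal L_1$ is a $4$-cycle with pendant edges at two opposite vertices. The graph $\mathcal L_n$ is obtained by replacing each edge of $\mathcal L_1$ by a copy of $\mathcal L_{n-1}$. Orient all edges from one end to the other.

Label the pendant edges of $\mathcal L_1$ by $1,6$, one branch by $2,3$, and the other by $4,5$. The edges of $\mathcal L_n$ are then words $e\in\{1,\dots,6\}^n$, and a word $v$ of length $n-j$ names a copy of $\mathcal L_j$. Put
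$$(w_c)_{c=1}^6=\big(\tfrac14,\tfrac18,\tfrac18,\tfrac18,\tfrac18,\tfrac14\big),\qquad(\epsilon_c)_{c=1}^6=(0,1,1,-1,-1,0).$$
Let $F_e$ be the unit vector of the edge $e$. For shorter words define
$$F_v=\sum_cw_cF_{vc},\qquad H_v=\tfrac14\sum_c\epsilon_cF_{vc}.$$

We use two facts from [DKO21]. The vectors $H_v$ form a basis of the cycle space $Z$; they are the vectors $h_j$ of that paper, normalized in $\ell_1$. Also, $\mathrm{Lip}_0(\mathcal L_n)$ is isometric to $Z^\perp$ in the $\ell_\infty$ edge space. By duality,
$$\lambda(\mathrm{Lip}_0(\mathcal L_n))=\min\{\|\mathrm{Id}-P\|_{\ell_1\to\ell_1}:\ P\text{ is a projection onto }Z\}.$$
An operator $Px=\sum_v\psi_v(x)H_v$ is such a projection exactly when $\psi_v(H_{v'})=\delta_{vv'}$.

### Lower bound

Fix a projection $P$ and an edge $e$. Let $v_j$ be the prefix of $e$ of length $n-j$. The *mass* of a copy is the sum of the coordinates of $PF_e$ on that copy. Let $m_j$ be the mass of $v_j$, so that $m_n=0$.

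For $j\ge1$, put $\gamma_j=\psi_{v_j}(F_e)$, and let $s_j$ be the value of $\epsilon$ at the letter of $e$ following $v_j$. The child $v_jc$ has mass $w_cm_j+\epsilon_c\gamma_j/4$.

Define $\kappa_0=-1$ and $\kappa_j=(3+\kappa_{j-1})/8$, so that $\kappa_j=\frac37-\frac{10}7\,8^{-j}$. Let $R_j$ be the $\ell_1$-norm of $F_e-PF_e$ on the copy $v_j$. We claim that
$$R_j\ge1+\kappa_j|m_j|+\sum_{i=1}^j2\kappa_i|s_i\gamma_i|.\tag{16}$$

For $j=0$, this says $|1-m_0|\ge1-|m_0|$. For the inductive step, write $m=m_j$, $\gamma=\gamma_j$ and $\kappa=\kappa_{j-1}$. The absolute masses of the six children are $|m|/4$, $a$ and $b$, each occurring twice, where $a,b$ are the two numbers $|m/8\pm\gamma/4|$. They satisfy
$$a+b=\max\{|m|/4,\ |\gamma|/2\},\qquad|a-b|\le|m|/4.$$

Apply the inductive hypothesis to the child containing $e$. On each other child, bound the norm from below by the absolute mass. If $s_j=0$, the mass terms add up to
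$$(1+\kappa)\frac{|m|}4+2(a+b)\ge(3+\kappa)\frac{|m|}4\ge\kappa_j|m|.$$
If $s_j\ne0$, let $a$ be the absolute mass of the child containing $e$. The mass terms add up to
$$\frac{|m|}2+(1+\kappa)a+2b=\frac{|m|}2+\frac{3+\kappa}2(a+b)-\frac{1-\kappa}2(a-b)\ge\kappa_j|m|+2\kappa_j|\gamma|.$$
This proves (16).

Now choose the letters of $e$ independently with law $(w_c)$. Conditionally on $v_j=v$,
$$\mathbb E[s_j\gamma_j]=\sum_cw_c\epsilon_c\psi_v(F_{vc})=\tfrac12\psi_v(H_v)=\tfrac12.$$
Since $\kappa_j>0$ for $j\ge1$, averaging (16) with $j=n$ gives
$$\|\mathrm{Id}-P\|\ge1+\sum_{j=1}^n\kappa_j\ge\frac{3n}7+\frac{39}{49}.$$

### Upper bound

Under the same law, the bits $\omega_k=|\epsilon_{e_k}|$ are independent and fair. Suppose that functions $a_k(\omega)\ge0$ satisfy
$$\mathbb E[a_k\mid\omega_1,\dots,\omega_k]=\omega_k.\tag{17}$$
Define
$$PF_e=\sum_{k=1}^na_k(\omega)\,\epsilon_{e_k}H_{e_1\dots e_{k-1}}.\tag{18}$$

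By (17), $\psi_v(F_{vc})=\epsilon_c$. So $\psi_v(H_v)=1$ and $\psi_v(F_v)=0$. It follows that $\psi_v(H_{v'})=0$ if $v'$ is a proper prefix of $v$ or is incomparable with $v$. If $v'$ properly extends $v$, then $\psi_v(F_{v'c})$ has the same value for $c=2,3,4,5$, so again $\psi_v(H_{v'})=0$. Thus $P$ is a projection onto $Z$.

**Blocks.** Fix $\ell\ge1$. Consider $\ell$ consecutive terms of (18), with all their bits equal to $1$ and with coefficients $b_i=2^{\ell-1-i}$, $0\le i<\ell$. Add these terms in order.

Before the term with index $i$ is added, the partial sum equals $m_iF_v$ on the copy $v$ indexing that term. Here $m_0=0$ and $m_{i+1}=m_i/8+b_i/4$, so $m_i=\frac23(1-4^{-i})b_i$. For $m,b\ge0$,
$$\|mF_v\pm bH_v\|_1=m/2+\max(m/2,b).$$
So adding the term raises the norm by $b_i-m_i/2$. The block has norm
$$\sum_{i<\ell}b_i\Big(\frac23+\frac{4^{-i}}3\Big)\le\Big(\frac23+\frac4{21}\Big)2^\ell=\frac67\,2^\ell.$$
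Consequently, any nonnegative multiple of a block has norm at most
$$\theta:=\frac{6/7}{1-2^{-\ell}}$$
times the sum of its coefficients.

**Choice of coefficients.** Read the bits in order. Maintain a collection of completed blocks and an open run. The open run consists of the last $j<\ell$ positions, with coefficients $2^{j-1},\dots,1$. Initially both are empty. Let $S$ be the sum of the coefficients in completed blocks. On reading $\omega_k$, perform the following steps.

1. If $S\ge2^\ell$, multiply all coefficients in completed blocks by the positive number $1-(2\omega_k-1)(2^j-\frac12)/S$.
2. If $\omega_k=1$, double the coefficients of the open run and append position $k$ with coefficient $1$. If the run now has length $\ell$, declare it a completed block and start an empty run.
3. If $\omega_k=0$, set the coefficients of the open run and of position $k$ to zero, and start an empty run.

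Let $a_k$ be the final coefficient of position $k$. From time $k$ onwards, this coefficient is a nonnegative martingale with initial value $\omega_k$. So (17) holds.

Steps 2 and 3 change the sum of all coefficients by $\frac12+(2\omega_k-1)(2^j-\frac12)$. If $S\ge2^\ell$, step 1 cancels the second term, and the sum rises by exactly $\frac12$. If $S<2^\ell$, the sum after the update is at most $2^{\ell+1}$. Hence, for every bit sequence,
$$\sum_ka_k\le n/2+2^{\ell+1}.$$

The final open run contributes norm at most $2^\ell$. Therefore
$$\|\mathrm{Id}-P\|\le1+\theta\big(n/2+2^{\ell+1}\big)+2^\ell=\frac{3n}7+O\big(n2^{-\ell}+2^\ell\big).$$
Choosing $2^\ell$ comparable to $\sqrt n$ completes the proof. ∎
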